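\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sG}{\mathsf{G}}

\begin{document}

\title[Limit laws for the nodal count]{Variance asymptotics and limit laws for the nodal count of the Random Plane Wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

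\begin{abstract}
We consider the number of nodal lines, and the number of positive nodal domains, of the Random Plane Wave in a rectangle of size $R$. We prove that each count has variance $aR^2\log R+bR^2+o(R^2)$, and we identify its fluctuations down to order $R$. After subtracting its mean and a multiple of $\int H_4(f)$, and dividing by $R$, the count converges in law to the sum of a Gaussian variable and an independent double Wiener integral over the space of lines. In particular the standardised number of positive nodal domains has a limit law, and the behaviour suggested by the Bogomolny--Schmit percolation model can hold only if a certain function of an angle vanishes identically. The main step is a power-saving bound on the fluctuations caused by large nodal lines, which we prove using wave packets and inequalities from communication complexity.
\end{abstract}

\maketitle

\section{Introduction}

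Let $f$ be the Random Plane Wave (RPW), the centred stationary Gaussian field on $\R^2$ with covariance $J_0(|x|)$. It solves $\Delta f=-f$ and is Berry's model for high energy eigenfunctions of chaotic billiards. This paper concerns the number of components of $\{f=0\}$ and of $\{f\ge0\}$ in a domain of large diameter $R$.

Nazarov and Sodin \cite{NS09,NS16} proved a law of large numbers for these counts, whose means are of order $R^2$. Bogomolny and Schmit \cite{BS} proposed that nodal domains behave like the clusters of critical percolation, which suggests Gaussian fluctuations with variance of order $R^2$. Local functionals can behave differently: the nodal length has variance of order $R^2\log R$ and is dominated by the fourth Wiener chaos \cite{Berry,NPR}. See \cite{GPS,Grotto} for recent limit theorems for local functionals. The component counts are not local, and the published estimates for them are much weaker.

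Beliaev, McAuley and Muirhead \cite{BMM22} showed that the variance is at least of order $R^3$ at many non-zero levels. They asked for its order at level zero, and whether the fluctuations are Gaussian. At level zero, Nazarov and Sodin \cite{NS20} obtained a polynomial lower bound with a small exponent for random spherical harmonics. The best published upper bound that we know of is $R^{7/2}$ \cite{BMMcov}. Limit theorems for component counts are available for fields with short-range correlations \cite{BMMclt} and for the discrete Gaussian free field \cite{MM}.

We prove a two-term expansion of the variance and a limit theorem at level zero (Theorem~\ref{t:main}). The fluctuations have three sources: a multiple of $\int H_4(f)$, of size $R\sqrt{\log R}$; a Gaussian term of size $R$; and a non-Gaussian term of size $R$. The last arises because the energy carried by the wave along each straight line fluctuates, and two such fluctuations interact where the lines cross. The proof makes no assumption about percolation of the nodal set.

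Like the constant in the law of large numbers, the coefficients of these terms are given by convergent series that we cannot evaluate. In particular we do not decide whether the logarithmic term is present. Section~\ref{ss:disc} states exactly what remains open.

\section{Main results}

Fix an open rectangle $D$ centred at the origin, with area $|D|$, and let $D_R=RD$. Let $N_\LS(R)$ and $N_\ES(R)$ be the numbers of components of $\{f=0\}$ and of $\{f\ge0\}$ contained in $D_R$. Put
\[
T_R=\int_{D_R}H_4(f(x))\,dx,\qquad H_4(u)=u^4-6u^2+3 .
\]

\subsection{Fluctuations at the nodal level}
Parametrise lines $\ell\subset\R^2$ by their direction $\theta\in[0,\pi)$ and signed distance $p$ from the origin, and let $\mathcal W$ be white noise with intensity $d\theta\,dp$. Let $\mathcal H$ be the space of real, even, $\pi$-periodic functions $h$ with $\int_0^\pi h(\theta)^2\,d\theta/\sin\theta<\infty$. For $h\in\mathcal H$ define the double Wiener--It\^o integral
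\[
\mathcal I_D(h)=\frac6\pi\iint\frac{h(\theta-\theta')}{|\sin(\theta-\theta')|}\,\one_{\{\ell\cap\ell'\in D\}}\,\mathcal W(d\ell)\,\mathcal W(d\ell').
\]
Its variance is $\frac{72}{\pi}|D|\int_0^\pi h(\theta)^2\,d\theta/\sin\theta$.

\begin{theorem}\label{t:main}
For $\star\in\{\LS,\ES\}$ there are $\gamma_\star\in\R$, $\sigma_\star\ge0$ and $h_\star\in\mathcal H$, independent of $D$, and a constant $b_\star(D)$, such that as $R\to\infty$
\begin{equation}\label{e:var}
\Var N_\star(R)=\frac{72}{\pi}\gamma_\star^2|D|\,R^2\log R+b_\star(D)R^2+o(R^2)
\end{equation}
and
\begin{equation}\label{e:law}
\frac{N_\star(R)-\E N_\star(R)-\gamma_\star T_R}{R}\ \longrightarrow\ \sigma_\star|D|^{1/2}Z+\mathcal I_D(h_\star)
\end{equation}
in law, with convergence of second moments. Here $Z$ is a standard Gaussian independent of $\mathcal W$. Moreover $\gamma_\LS=2\gamma_\ES$, $h_\LS=2h_\ES$ and $\sigma_\ES>0$.
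\end{theorem}

\begin{corollary}\label{c:main}
\leavevmode
\begin{enumerate}
\item If $\gamma_\LS\ne0$, both counts satisfy the central limit theorem with variance of order $R^2\log R$, and their correlation with $T_R$ tends to $\operatorname{sign}\gamma_\LS$.
\item If $\gamma_\LS=0$, then $(N_\star(R)-\E N_\star(R))/R$ converges to the right side of \eqref{e:law}, which is Gaussian (possibly degenerate) if and only if $h_\LS=0$.
\end{enumerate}
In either case $\Var N_\ES(R)$ is asymptotic to a positive multiple of $R^2\log R$ or of $R^2$, and the standardised count $(N_\ES-\E N_\ES)/\sqrt{\Var N_\ES}$ converges in law to a variable of unit variance.
\end{corollary}

\subsection{Further discussion and open questions}\label{ss:disc}
The proof expresses $\gamma_\star+h_\star(\theta)$ as a series of fourth chaos kernels evaluated at two antipodal pairs of wave vectors at angle $\theta$, with $\gamma_\star$ the value of the series at $\theta=0$. Informally, this function measures how the density of nodal lines responds when two weak plane waves at angle $\theta$ are added to $f$.

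By Corollary~\ref{c:main}, $N_\LS$ has Gaussian fluctuations with variance of order $R^2$ if and only if $\gamma_\LS=0$, $h_\LS=0$ and $\sigma_\LS>0$. We see no reason for such a cancellation, but we have not excluded it.

\begin{question}
Is $\gamma_\LS\ne0$?
\end{question}

We also do not prove that $\sigma_\LS>0$. So for $N_\LS$, unlike $N_\ES$, our results leave open the degenerate possibility that all three coefficients vanish.

\subsection{Outline of the method}
We sort the closed nodal lines, which we call loops, by their size $L$. For fixed $L$ their number is a local functional, and its limit law follows from the chaos expansion. The difficulty is to show that large $L$ contribute little.

A disc of radius $L$ contains at most $L^{3/4+\epsilon}$ loops of size $L$ (Proposition~\ref{p:cross}). Two such discs at distance $d$ are correlated only through waves whose directions lie in a sector of angle $L/d$. By rotation invariance this sector carries a fraction $O(L/d)$ of the variance. That suffices for $d\ll L^{3/2}$, but at larger distances we need a second factor $L/d$.

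To gain it we cut the disc into slabs parallel to the sector, which see independent wave packets. One can follow a loop through the slabs by passing short messages between them, and short messages cannot be informative about many sectors at once. This bounds the interaction between separated packets in $L^1$ (Lemma~\ref{l:L1}). Rare events could still make the interaction large in $L^2$. We show that such events affect only boundedly many stretches of a long tube (Lemma~\ref{l:blocks}), so they can be absorbed by induction on $d$.

Several ideas are borrowed. Lemma~\ref{l:info}(a) is an $L^2$ version of a bound of Hadar, Liu, Polyanskiy and Shayevitz \cite{HLPS}. The second inequality in Lemma~\ref{l:info}(b) is due to Jayram \cite{Jay}; see \cite{BGMNW} for its use in distributed estimation. Counting components by short explorations goes back to \cite{CRT}, and the induction is modelled on that of Bourgain and Guth \cite{BG}. McAuley and Muirhead \cite{MM} used chaos expansions for cluster counts of the free field.

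\section{Fluctuations of the nodal count}

In this section we prove the main results, subject to Propositions~\ref{p:cross} and~\ref{p:tail}. Throughout, $\|\cdot\|$ is the $L^2$ norm or the operator norm, $B(r)$ is the centred disc of radius $r$, and $C,c$ are positive constants that may change from line to line.

\subsection{Decomposition by size}
Let $\mu$ be the uniform probability measure on the unit circle, and $e_\theta=(\cos\theta,\sin\theta)$. We write $f(x)=I_1(e^{ix\cdot k})$, where $I_q$ is the multiple Wiener integral on Hermitian functions in $L^2(\mu^q)$. Let $P_q$ and $P_{\ge q}$ be the chaos projections. For a functional $X$ of $f$ put $X(x)=X(f(x+\cdot))$ and $X[R]=\int_{D_R}X(x)\,dx$.

If $A$ is a contraction, its second quantisation $\Gamma(A)$ acts on the $q$-th chaos as $A^{\otimes q}$. It is a Markov operator, and a conditional expectation when $A$ is a projection \cite[Chapter 4]{Janson}. Let $Q_M$ be the projection onto the modes $e^{ij\theta}$, $|j|\le M$, and let $Q_Mf$ be the corresponding truncation of the Bessel expansion of $f$.

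Each loop is the outer boundary of exactly one nodal domain. When $\star=\ES$ we count only the loops for which this domain is positive. Then $N_\star(R)$ is the number of counted loops in $D_R$. By the Faber--Krahn inequality every loop has diameter greater than $2$, and $B(r)$ contains at most $Cr^2$ loops.

Fix a smooth $\psi\ge0$ supported in $[1/2,2]$ with $\sum_L\psi(r/L)=1$ for $r\ge2$, where $L$ always ranges over $2,4,8,\dots$. Fix a smooth radial $\varphi:\R^2\to[0,1]$ supported in $B(1)$ with integral one. For a loop $\mathcal L$, let $z_\omega(\mathcal L)$ and $r_\omega(\mathcal L)$ be the centre and the diagonal length of its bounding rectangle with one side parallel to $e_\omega$. Define
\begin{equation}\label{e:F}
F_L=\frac1\pi\int_0^\pi\sum_{\mathcal L}\psi\Big(\frac{r_\omega(\mathcal L)}L\Big)\varphi\Big(\frac{z_\omega(\mathcal L)}L\Big)\,d\omega,\qquad \xi_L=L^{-2}F_L .
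\end{equation}
This functional is rotation invariant and involves only loops in $B(2L)$ of diameter at least $L/4$.

\begin{lemma}\label{l:stab}
We have $|F_L|\le CL^2$ and $\|P_{\ge q}F_L\|\le CL^Cq^{-c}$. For $M\ge CL$ we have $\|F_L(f)-F_L(Q_Mf)\|\le Ce^{-cM}$.
\end{lemma}

\begin{proof}
If $|f|+|\nabla f|\le\eta$ at a point and $\|f\|_{C^2}\le K$ nearby, then $|f|+|\nabla f|\le C\eta$ on a disc of radius $\eta/K$. By Markov's inequality for the area of this set, this happens in $B(3L)$ with probability at most $CL^2K^2\eta$.

So outside an event of probability $CL^C\epsilon^c$ we have $|f|+|\nabla f|\ge\epsilon^{1/10}$ and $\|f\|_{C^2}\le\epsilon^{-1/100}$ on $B(3L)$. A perturbation of $C^1$ norm $\epsilon$ then moves the nodal set by an isotopy of size at most $\epsilon^{1/2}$, and changes $F_L$ by at most $CL^2\epsilon^{1/2}$. Apply this to a small Ornstein--Uhlenbeck perturbation, and to $f-Q_Mf$, which is exponentially small on $B(3L)$.
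\end{proof}

We record two consequences. First, for contractions $A,A'$,
\begin{equation}\label{e:cont}
\|\Gamma(A)F_L-\Gamma(A')F_L\|\le CL^C\|A-A'\|^c .
\end{equation}
Second, the bound $|J_j(r)|\le Cr^{-1/2}$ for $|j|\le r/2$ gives
\begin{equation}\label{e:modes}
\|Q_Me^{ix\cdot k}Q_M\|\le CM|x|^{-1/2}.
\end{equation}
Taking $M=CL+|x|^{1/100}$, any $X,X'$ that obey the conclusions of Lemma~\ref{l:stab} satisfy
\begin{equation}\label{e:decay}
|\Cov(P_{\ge q}X,X'(x))|\le CL^C(1+|x|)^{-0.49\min(q,5)},\qquad q\ge1 .
\end{equation}

The next two results are proved in Appendix~\ref{a:cross} and Section~\ref{s:large} respectively.

\begin{proposition}\label{p:cross}
Let $\epsilon,A>0$. With probability $1-O(r^{-A})$, the disc $B(10r)$ contains at most $r^{3/4+\epsilon}$ disjoint nodal arcs of diameter at least $r$. In particular $\|F_L\|\le C_\epsilon L^{3/4+\epsilon}$.
\end{proposition}

\begin{proposition}\label{p:tail}
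Let $\nu_L$ be the spectral measure of the stationary field $P_{\ge3}F_L(x)$. For every $A$ and all $0<R\le L^A$,
\[
\nu_L(B(1/R))\le C_AL^{4-1/100}R^{-2}.
\]
\end{proposition}

To pass from spectral measures to variances we use the standard bound
\begin{equation}\label{e:FT}
\int_0^{2\pi}|\widehat{\one_D}(re_\theta)|^2\,d\theta\le C(1+r)^{-3},\qquad\widehat{\one_D}(\kappa)=\int_De^{ix\cdot\kappa}dx .
\end{equation}

\begin{lemma}\label{l:red}
$N_\star(R)-\E N_\star(R)$ differs from $\sum_{L\le CR}P_{\ge3}\xi_L[R]$ by $O(R^{1-c})$ in $L^2$.
\end{lemma}

\begin{proof}
We have $N_\star(R)-\sum_{L\le CR}\xi_L[R]=\sum_{L\le CR}E_L$, with $E_L=L^{-2}\int X_{L,x}\,dx$. Here $X_{L,x}$ is $F_L(x)$ with each term multiplied by
\[
\one_{\{\mathcal L\subset D_R\}}-L^{-2}\int_{D_R}\varphi\big((z_\omega(\mathcal L)-y)/L\big)\,dy .
\]
It vanishes unless $x$ is within $4L$ of $\partial D_R$, so $\|E_L\|\le CRL^{-1/5}$ by Proposition~\ref{p:cross}. The proof of Lemma~\ref{l:stab} applies to $X_{L,x}$ if we also exclude almost double zeros on the sides of $D_R$ and almost zeros at its corners. Hence $\Var E_L\le CL^CR^{1.51}$ by \eqref{e:decay}. We use the first bound for $L>R^c$ and the second for $L\le R^c$.

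The first chaos of $\xi_L$ is a multiple of $f(0)$ with coefficient at most $\|\xi_L\|\le CL^{-6/5}$, and $\Var f[R]=O(R)$ by \eqref{e:FT}.

By rotation invariance the second kernel has the form $K_2(e_\theta,-e_{\theta'})=\sum_jc_je^{ij(\theta-\theta')}$. Lemma~\ref{l:stab} and Cauchy--Schwarz give $\sum|jc_j|\le CL^{3/10}$. The variable $\xi_L(Q_Mf)$ is homogeneous of degree zero in finitely many standard Gaussians, so it is independent of the sum of their squares. Letting $M\to\infty$ gives $\sum c_j=0$. Thus $|K_2(k_1,k_2)|\le CL^{3/10}|k_1+k_2|$, and \eqref{e:FT} gives $\Var P_2\xi_L[R]\le CL^{3/5}R\log R$. Now sum over $L\le CR$.
\end{proof}

\subsection{The variance}
By Lemma~\ref{l:stab} the kernels $K_q^L$ of $\xi_L$ are smooth, and for $q\le4$ their derivatives of any fixed order are $O(L^C)$. Put
\[
\gamma_L=K_4^L(k,k,-k,-k),\qquad\zeta_L=P_{\ge3}\xi_L-\gamma_LH_4(f(0)).
\]
The number $\gamma_L$ is real and does not depend on $k$.

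\begin{lemma}\label{l:fixed}
We have $\Var T_R=R^2\big(\frac{72}\pi|D|\log R+c_D+o(1)\big)$ for some $c_D\in\R$. If $X$ is $H_4(f(0))$, or $\zeta_{L'}$ with $L'\le L$, then $R^{-2}\Cov(\zeta_L[R],X[R])$ converges, with error $O(L^CR^{-c})$, to $|D|$ times a constant independent of $D$. The convergence also holds in each chaos separately.
\end{lemma}

\begin{proof}
Let $r=|x|\ge1$ and $e=x/r$. By stationary phase, two smooth kernels $K,K'$ of order $q\in\{3,4\}$ contribute
\[
\frac{q!}{(2\pi r)^{q/2}}\sum_{\epsilon\in\{\pm1\}^q}(\overline KK')(\epsilon_1e,\dots,\epsilon_qe)\,e^{i(r-\pi/4)\sum\epsilon_j}+O(L^Cr^{-q/2-1})
\]
to the covariance at $x$. The higher chaoses contribute $O(L^Cr^{-9/4})$ in total, by \eqref{e:decay}. The only non-oscillating main terms have $q=4$ and $\sum\epsilon_j=0$. They vanish if one functional is $\zeta_L$, and they sum to $36/(\pi r)^2$ if both are $H_4$.

It remains to integrate against $2\pi r\,g(r/R)\,dr$, where $g(r)$ is the average of $|D\cap(D+re_\theta)|$ over $\theta$. This function is decreasing and Lipschitz, with $g(0)=|D|$. The term $36/(\pi r)^2$ gives the logarithm. For the other terms, replace $g$ by $|D|$ when $r\le\sqrt R$, and integrate the oscillating terms by parts when $r>\sqrt R$.
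\end{proof}

Proposition~\ref{p:tail} and \eqref{e:FT} give $\Var P_{\ge3}\xi_L[R]\le C_AR^2L^{-1/100}$ for $R\le L^A$. Compare the values at $R=L^{A/2}$ and $R=L^A$ using Lemma~\ref{l:fixed}, with $A$ large. This gives $\gamma_L^2\le CL^{-1/100}$. By Cauchy--Schwarz we then have
\begin{equation}\label{e:tail}
\Var\zeta_L[R]+|\Cov(\zeta_L[R],T_R)|\le CR^2L^{-c}
\end{equation}
for $2\le R\le L^A$. Lemma~\ref{l:fixed} extends this to all $R\ge2$.

Set $\gamma_\star=\sum_L\gamma_L$. By Lemma~\ref{l:red},
\begin{equation}\label{e:exp}
N_\star(R)-\E N_\star(R)=\gamma_\star T_R+\sum_L\zeta_L[R]+O_{L^2}(R^{1-c}).
\end{equation}
Now \eqref{e:var} follows from Lemma~\ref{l:fixed} and \eqref{e:tail} by dominated convergence.

\subsection{The limit law}
Put $h_L(\theta)=K_4^L(e_0,-e_0,e_\theta,-e_\theta)-\gamma_L$.

\begin{lemma}\label{l:law}
Let $\zeta$ be a finite sum of the $\zeta_L$, and $h$ the corresponding sum of the $h_L$. Then $R^{-1}(P_4\zeta[R],(1-P_4)\zeta[R])$ converges in law, with second moments, to $(\mathcal I_D(h),\sigma|D|^{1/2}Z)$, for some $\sigma\ge0$ independent of $D$.
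\end{lemma}

\begin{proof}
By \eqref{e:decay} and dominated convergence it suffices to treat finitely many chaoses. The $q$-th kernel of $\zeta[R]/R$ is $RK_q\widehat{\one_D}(R\sum k_j)$, with $K_q$ smooth. By \eqref{e:tail} the spectral measure of $\zeta$ gives mass $O(r^2)$ to $B(r)$. So by \eqref{e:FT} we may replace $\one_D$ by a function $\phi$ with $\hat\phi\in C_c^\infty$, with an $L^2$ error that is small uniformly in $R$.

\emph{Chaoses $q\ne4$.} Let $\mu_j(\kappa)$ be the $\mu^{*j}$-measure of the disc of radius $C/R$ about $\kappa$. The squared norm of the $j$-th contraction of the kernel is at most
\begin{equation}\label{e:contr}
CR^4\mu_q(0)\sup_\kappa\mu_j(\kappa)\mu_{q-j}(\kappa),\qquad1\le j<q .
\end{equation}
The density of $\mu^{*2}$ is a multiple of $|\kappa|^{-1}(4-|\kappa|^2)^{-1/2}$. Hence $\mu_j\le C/R$ for all $j$, $\mu_j\le CR^{-2}\log R$ for $j\ge3$, $\mu_1\mu_2\le CR^{-3}$, and $\mu_q(0)\le CR^{-2}$ for $q=3$ and $q\ge5$. So \eqref{e:contr} tends to zero. The variances converge by Lemma~\ref{l:fixed}, and these chaoses have Gaussian limits by the fourth moment theorem \cite[Theorem 5.2.7]{NP}.

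\emph{The fourth chaos.} Four unit vectors sum to zero only if they form two antipodal pairs. Call a quadruple degenerate if it is a permutation of $(k,k,-k,-k)$. At distance about $\epsilon$ from the degenerate set we have $K_4=O(\epsilon)$. The part of $\{|\sum k_j|\le C/R\}$ at this distance has measure $O(R^{-2})$. Indeed two of the vectors make an angle of order $\epsilon$ modulo $\pi$, so their sum has density $O(1/\epsilon)$, while the other two range over a set of measure $O(\epsilon)$. Summing over dyadic $\epsilon$, we may assume with a small error that $K_4$ vanishes near the degenerate set.

The support of the kernel now has three symmetric pieces. On one of them $k_1+k_2$ and $k_3+k_4$ are $O(1/R)$, and $K_4=h(\theta_1-\theta_3)+o(1)$. Approximate $h(\theta-\theta')$ uniformly by sums of products $g(\theta)g'(\theta')$ of smooth $\pi$-periodic functions with separated supports. Each product contributes $3\int\phi\,U_gU_{g'}\,dx$, where
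\[
U_g(x)=R^{1/2}I_2\big(g(\theta_1)\,\eta(R|k_1+k_2|)\,e^{iRx\cdot(k_1+k_2)}\big)
\]
and $\eta$ is a smooth even cutoff equal to one on a large interval. With $\check\eta(p)=\frac1{2\pi}\int\eta(v)e^{ivp}dv$, a change of variables gives
\[
\Cov(U_g(x),U_{g'}(y))\to\frac2\pi\int_0^\pi g(\theta)g'(\theta)\,(\check\eta*\check\eta)\big((x-y)\cdot e_\theta^\perp\big)\,d\theta
\]
for any $g,g'$. The kernels of the $U_g(x)$ have operator norm $O(R^{-1/2})$. By the Peccati--Tudor theorem \cite[Theorem 6.2.3]{NP}, the $U_g(x)$ converge jointly to
\[
\sqrt{2/\pi}\int g(\theta)\,\check\eta(x\cdot e_\theta^\perp-p)\,\mathcal W(d\theta\,dp),
\]
independently of the limits of the other chaoses. They are equicontinuous in mean square, so the integrals over $x$ converge as well. The limit of $3\int\phi\,U_gU_{g'}$ is the double integral with kernel $\frac6\pi g(\theta)g'(\theta')\phi(\ell\cap\ell')/|\sin(\theta-\theta')|$. Removing the approximations gives $\mathcal I_D(h)$.
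\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:law} and \eqref{e:tail}, $\Var\mathcal I_D(h_L)\le CL^{-c}$. So $h_\star=\sum h_L$ converges in $\mathcal H$, and \eqref{e:law} follows from \eqref{e:exp}, \eqref{e:tail} and Lemma~\ref{l:law}. Since $F_L^\LS(f)=F_L^\ES(f)+F_L^\ES(-f)$, the even kernels for $\LS$ are twice those for $\ES$.

To prove $\sigma_\ES>0$ it suffices to show that $\Var P_3N_\ES(R)\ge cR^2$. Orient the nodal lines with $\{f>0\}$ on the left, and let $X$ be their total signed curvature in $D_R$. The loops contribute $2\pi(N_\ES(f)-N_\ES(-f))$. Each arc ending on $\partial D_R$ contributes $O(1)$, as one sees by closing it along the boundary. Arcs of diameter greater than $r$ contribute $O(Rr^{-1/5})$ in $L^2$, by Proposition~\ref{p:cross}. For fixed $r$ the shorter arcs contribute a variance $o(R^2)$, by the ergodic theorem along each side. So it suffices to show that $\Var P_3X\ge cR^2$.

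Let $g$ be in the Cameron--Martin space. On the nodal set of $f+g$ the Hessian is traceless, and the traceless part of $\nabla^2f$ is independent of $(f,\nabla f)$. So by the Kac--Rice formula
\[
\E X(f+g)=\int_{D_R}\frac{e^{-g^2/2}}{\sqrt{2\pi}}\,\E\big[\mathbf n^{T}(\nabla^2g+\tfrac12gI)\,\mathbf n\big]\,dx,\qquad\mathbf n=\frac{\nabla f+\nabla g}{|\nabla f+\nabla g|}.
\]
The part of the integrand that is cubic in $g$ is a positive multiple of $\nabla g^T(\nabla^2g)\nabla g+\frac12g|\nabla g|^2$. By the Cameron--Martin formula its symbol gives the kernel of $P_3X$. When $k_1+k_2+k_3=0$ the symbol equals
\[
(k_1\cdot k_2)(k_1\cdot k_3)-\tfrac12k_2\cdot k_3=\tfrac12 .
\]
Since $\mu^{*3}$ has positive density near the origin, $\Var P_3X\ge cR^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
For $T_R/R$ the bound \eqref{e:contr} is $O(\log R)$, while the squared variance is of order $\log^2R$. So $T_R$ is asymptotically Gaussian, which gives (1). A non-zero element of the second chaos has positive fourth cumulant, which gives (2). The last assertion follows since $\sigma_\ES>0$.
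\end{proof}

\section{The contribution of large loops}\label{s:large}

In this section we prove Proposition~\ref{p:tail}, deferring Lemmas~\ref{l:L1} and~\ref{l:tree} to Section~\ref{s:info}. We may assume that $L$ is large, and we write $F=F_L$. Fix a small $\delta>0$ and put
\[
n=\lceil L^\delta\rceil,\qquad\lambda=L^{\delta^2}.
\]
We write $X\lessapprox Y$ for $X\le Cn^CY$. The exponents in $n^C$ and $\lambda^C$ are absolute, while other constants may depend on $\delta$ and $A$. An error or a probability is \emph{negligible} if it can be made $O(L^{-A})$ for any prescribed $A$. We omit negligible errors from equations. All variables in this section are bounded by powers of $L$, so it does not matter in which $L^p$ these errors are measured. By \eqref{e:cont}, a negligible change in a contraction has a negligible effect when its second quantisation is applied to $F$.

\subsection{Reduction to a narrow sector}
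Let $S_\alpha=\{\pm e_\theta:|\theta|\le\alpha\}$. Let $u(\alpha,d)$ be the mass that the spectral measure of $\Gamma(\one_{S_\alpha})P_{\ge3}F$ gives to the strip $\{|\kappa_1|\le1/d\}$, and put $u(d)=u(L/d,d)$. For small $\alpha$ and large $d$ the third chaos does not contribute, since its frequencies have $|\kappa_1|\ge1/2$.

Centred functionals of disjoint sectors are orthogonal, and $F$ is rotation invariant. So Proposition~\ref{p:cross} gives
\begin{equation}\label{e:base}
u(d)\le C(L/d)\|F\|^2\le C\lambda L^{5/2}/d .
\end{equation}
Since $\varphi$ is smooth, $\nu_L$ has negligible mass outside $B(\lambda/L)$. Using only rotations by angles at most $L/(\lambda d)$, the same argument therefore gives
\begin{equation}\label{e:rot}
u(\alpha,d)\le C\lambda\,\frac{\alpha d}L\,u(d/2),\qquad\alpha\le L/d .
\end{equation}

\begin{proposition}\label{p:rec}
For $L^{1.48}\le d\le d_1:=L^2n^{-20}$,
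\[
d^2u(d)\le C\lambda^C\max_{dn^{-C}\le d'\le d/n}d'^2u(d')+Cn^CL^{43/8}d^{-15/16}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:tail}]
At $d=L^{46/31}$ both $L^{5/2}d$ and $L^{43/8}d^{-15/16}$ equal $L^{4-1/62}$. Use \eqref{e:base} below this value and Proposition~\ref{p:rec} above it. There are at most $2/\delta$ steps, so
\begin{equation}\label{e:u}
d^2u(d)\lessapprox L^{4-1/62},\qquad L\le d\le d_1 .
\end{equation}

Let $\mathsf C(|x|)$ be the covariance function of $P_{\ge3}F$. Then
\[
\nu_L(B(1/R))\le CR^{-2}\int_0^\infty\mathsf C(t)\,t\,e^{-t^2/R^2}dt .
\]
The range $t\le CL^{1.1}$ contributes $O(L^{3.8})$ to the integral. After a smooth dyadic partition it suffices to show that
\begin{equation}\label{e:bump}
\Big|\frac1d\int\mathsf C(t)\phi(t/d)\,dt\Big|\lessapprox L^{4-1/62}d^{-2}
\end{equation}
for $L^{1.1}\le d\le L^{A+1}$ and uniformly smooth $\phi$ supported in $[1,4]$.

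Suppose that $d\le d_1$. Let $\chi$ be a smooth cutoff supported in $S_{\lambda L/d}$ and equal to one on $S_{\lambda L/2d}$. For $t\ge d$ and $M=CL$, the operator $Q_M(1-\chi^2)e^{it\cos\theta}Q_M$ is negligible by non-stationary phase. So we may replace $F$ by $\Gamma(\chi)F$. Then the left side of \eqref{e:bump} is at most $Cu(d/\lambda)$, and \eqref{e:u} applies.

Suppose that $d>d_1$. Use the cutoff $\chi$ belonging to $d_1$, put $d_2=d_1/\lambda^2$, and let
\[
G=\frac1{d_2}\int\Gamma(\chi)P_{\ge3}F(te_0)\,\eta(t/d_2)\,dt,
\]
where $\hat\eta$ is smooth, supported in $[-1,1]$ and equal to one near zero. On the Fourier side we see that $\mathsf C$ may be replaced in \eqref{e:bump} by the covariance of $G$. Moreover $G=P_{\ge4}G=\Gamma(Q_{\lambda L})G$ and $\|G\|^2\le Cu(d_2)$. By \eqref{e:modes} this covariance is at most $C(\lambda L)^4d^{-2}u(d_2)$, which gives \eqref{e:bump}. Finally take $\delta$ small.
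\end{proof}

For the rest of the section $d$ is as in Proposition~\ref{p:rec}. We refer to $t\in[0,d]$ as time.

\subsection{Wave packets}
Let $n^3\le a\sqrt d\le n^7$. A \emph{system of resolution $a$} is a family of cutoffs $\chi_s$ supported in $|\theta-\theta_s|\le a$, with $|\chi_s^{(j)}|\le C_ja^{-j}$ and $\sum\chi_s^2\le1$. The centres $\theta_s\in[-3L/d,3L/d]$ form a progression of step $a$. We call $s$ a \emph{row}. A \emph{band of width $\alpha$} is a set of about $\alpha/a$ consecutive rows.

With independent, suitably normalised complex white noises $W_s$ on $\R$, we can write $f$ as the sum of the fields
\[
f_s(x)=\operatorname{Re}\int\chi_s(\theta)e^{ix\cdot e_\theta}\,dW_s(\theta)
\]
and an independent remainder. Put $F_t=\E[F(te_0)\mid(W_s)]$. Let $\tilde\chi$ multiply row $s$ by a smooth cutoff that equals one on the support of $\chi_s$ and is supported in $|\theta-\theta_s|\le2a$. Then $\Gamma(\tilde\chi)F_t=F_t$.

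Let $X_t=-i\partial_\theta+t\sin\theta$, which is conjugate to $X_0$ by $e^{it\cos\theta}$. Diagonalising $X_t$ turns $(W_s)$ into a white noise indexed by pairs $(s,y)$. We call this \emph{frame $t$}. The variable $(s,y)$ of frame $t'$ has \emph{height} $y+(t-t')\sin\theta_s$ at time $t$. Variables of frame $0$ are called \emph{packets}. For a set $E$ of indices in some frame, $\Gamma_E$ is the conditional expectation given those variables. We use two facts.
\begin{itemize}
\item[(W1)] Up to negligible errors, a variable of frame $t'$ affects $f$ on $te_0+B(3L)$ only at points whose second coordinate is within $\lambda(a|t-t'|+1/a)$ of its height. The kernel of $\tilde\chi$ from frame $t'$ to frame $t$ is localised in the same way.
\item[(W2)] Call a set $E$ of packets \emph{simple} if it meets each row in a subinterval of $[-100L,100L]$. If $E$ is simple and $|t-t'|\ge a^{-2}$, then on each row
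\[
\|\one_J(X_t)\,\tilde\chi\,\one_E\,\tilde\chi\,\one_{J'}(X_{t'})\|\le\lambda\big(|J||J'|/|t-t'|\big)^{1/2},\qquad J,J'\subset\R.
\]
\end{itemize}
Fact (W1) follows by non-stationary phase, since $L^2/d\le1/a$. For (W2), write $\one_E$ as a superposition of translations of $\theta$. Only translations by $|v|\le4a$ matter, and their total weight is $O(\log L)$. For each of them the phase $t\cos\theta-t'\cos(\theta+v)$ has second derivative of order $|t-t'|$. Van der Corput's lemma bounds the kernel by $C|t-t'|^{-1/2}\log L$, and we take the Hilbert--Schmidt norm.

For simple $E$ put $\sT_E=\Gamma_E\Gamma(\rho\tilde\chi)$, where $1-\rho$ is a large negative power of $L$. The factor $\rho$ has a negligible effect on $F_t$. It ensures that negligible changes to the contraction remain negligible when $\sT_E$ is applied to any polynomially bounded function.

A \emph{mixed projection}, in a given frame, is an operator
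\[
\Pi=\Gamma_E-\Gamma_{E\setminus E^+}-\Gamma_{E\setminus E^-}+\Gamma_{E\setminus(E^+\cup E^-)},
\]
where $E^+,E^-\subset E$ are disjoint. It restricts each chaos kernel to the tuples of indices that lie in $E$ and meet both $E^+$ and $E^-$.

\begin{lemma}\label{l:L1}
Fix a band of width $\alpha$, a frame $t'$, a time $t$, and $m$ with $\lambda(a|t-t'|+1/a)\le m\le L$. Let $\Pi_j$ be $O(L/m)$ mixed projections in this band and frame. Suppose that at time $t$ the heights in $E_j^+$ exceed those in $E_j^-$ by at least $10m$, and that the heights of different $E_j$ lie in intervals at least $10m$ apart. Then
\[
\sum_j\|\Pi_jF_t\|_1\lessapprox\alpha L^{19/8}m^{-13/8}.
\]
\end{lemma}

For the next two lemmas fix a band of width $\alpha$, and put
\[
m=\lambda^2/a,\qquad\Lambda=\alpha L^2d^{-5/8}.
\]
Consider a frame $t'$ with $|t-t'|\le2a^{-2}$. A non-negative function is \emph{thin at time $t$} if it depends only on variables of such a frame whose heights lie in a set of length $O(nm)$.

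Given a height $y_0$ and $100m\le r\le1000L$, let $v_t=\Pi F_t$ for the following mixed projection. The set $E$ consists of the variables of the band with height within $r-3m$ of $y_0$, and $E^+,E^-$ consist of those more than $3m$ above and below $y_0$. Form a tree of intervals with roots $I^+=[y_0,y_0+r]$ and $I^-=[y_0-r,y_0]$, by dividing every interval of length at least $100nm$ into $n$ equal children.

\begin{lemma}\label{l:tree}
There are functions $0\le\pi_I,\vartheta_I\le L^C$ with means $\lessapprox\Lambda$ such that $\pi_I$ depends only on variables with height within $3m$ of $I$, $\vartheta_I$ is thin, and
\[
|v_t|\le C(\pi_{I^+}+\pi_{I^-}),\qquad\pi_I\le\vartheta_I+C\sum_{I'\text{ child of }I}\pi_{I'} .
\]
\end{lemma}

In particular $\|v_t\|_1\lessapprox\Lambda$. If $|I|\lessapprox m$, then iteration bounds $\pi_I$ by a sum of $n^C$ thin functions with total mean $\lessapprox\Lambda$.

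\subsection{Large values occur in few blocks}
Divide $[0,d]$ into $n$ equal \emph{blocks}, and into $n^5$ equal \emph{sub-blocks}.

\begin{lemma}\label{l:blocks}
Let $E$ be simple. Suppose that either
\begin{enumerate}
\item each $Y_t$ is a sum of $n^C$ functions that are thin at time $t$, with total mean $\lessapprox\Lambda$; or
\item $Y_t=|v_t|$, defined with $t'=t$, $r=1000L$ and some $y_0=y_0(t)=O(L)$.
\end{enumerate}
Then, outside a negligible event, there is a random set of $O(1)$ blocks such that the average of $\sT_EY_t$ over every sub-block outside them is $\lessapprox\Lambda$.
\end{lemma}

\begin{proof}
(1) We use the following inequality from \cite{CDP}. If $Z_1,\dots,Z_q$ are jointly Gaussian standard vectors whose joint covariance is at most $p$ times the identity, then $\E\prod g_i(Z_i)\le\prod\|g_i\|_p$ for $g_i\ge0$.

Fix $q$, and let $g_1,\dots,g_q$ be thin at times at least $d/n$ apart. By Mehler's formula $\E\prod\sT_Eg_i=\E\prod g_i(Z_i)$, where the cross-covariances are $\rho^2$ times the operators in (W2). These have norm at most $C\lambda nm\sqrt{n/d}\le1/n$. So we may take $p=1+q/n$, and then $\|g_i\|_p\le C\|g_i\|_1$ up to a negligible error.

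Hence the product of the averages over $q$ sub-blocks that are $d/n$ apart has mean at most $(Cn^C\Lambda)^q$. They all exceed $Cn^{C+6}\Lambda$ with probability at most $n^{-6q}$. There are at most $n^{5q}$ choices of sub-blocks, and we take $q$ large.

(2) Let $r_k=1000Ln^{-k}$ be the length of the intervals of generation $k$. Let $T$ range over the affine functions of $t$ whose coefficients are multiples of $L^{-3}$ of size at most $L^2$. For a sub-block $\beta$ put
\[
\mathcal A_k(T,\beta)=\frac1{|\beta|}\int_\beta\ \sum_I\sT_E\pi_{t,I}\ dt,
\]
where $I$ runs over the intervals of generation $k$ at time $t$ that are within $n^2r_k$ of $T(t)$. We must bound $\mathcal A_0(0,\beta)$. If $r_{k+1}<\lambda^2ad$, then $r_k\lessapprox m$, and (1) bounds $\mathcal A_k(T,\beta)$ for all $T$ simultaneously.

If $r_{k+1}\ge\lambda^2ad$, we claim that the following holds outside a negligible event. For every $T$ there are $O(1)$ affine functions $T'$ such that
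\begin{equation}\label{e:lines}
\mathcal A_k(T,\beta)\le Cn^C\Lambda+C\sum_{T'}\mathcal A_{k+1}(T',\beta)
\end{equation}
for all $\beta$ outside $O(1)$ blocks. There are $O(1)$ generations, so this proves the lemma.

Apply Lemma~\ref{l:tree}, and treat the terms $\vartheta_I$ by (1). A \emph{site} is a pair $(j,\beta)$ with $|j|\le3n^3$. Its value is the average over $\beta$ of $\sT_E\pi_{t,I}$, where $I$ is the interval of generation $k+1$ containing $T(t)+jr_{k+1}$. Call the site bad if its value exceeds $Cn^C\Lambda$, with $C$ chosen so that this has probability at most $n^{-20}$. The other sites contribute to the first term of \eqref{e:lines}.

By (W1), up to a negligible error, the value of a site depends only on the packets whose height is within $3r_{k+1}$ of $T(t)+jr_{k+1}$ for some $t\in\beta$. A packet used by two sites that are $d/n$ apart in time has slope within $Cn^4r_{k+1}/d$ of that of $T$. It therefore passes within $4r_{k+1}$ of the midpoints of both sites. So all packets used by both stay within $Cnr_{k+1}$ of a single $T'$ on $[0,d]$.

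Take a maximal family of bad sites that are $d/n$ apart in time and such that no packet is used by three of them. Finner's inequality \cite{Finner} states that if each of a set of independent variables affects at most two of the events $\mathcal E_i$, then $\PP(\bigcap\mathcal E_i)\le\prod\PP(\mathcal E_i)^{1/2}$. So the family has at least $q$ members with probability at most $(7n^8n^{-10})^q$. For large $q$ this is negligible, even after summing over $T$.

Otherwise, by maximality, every bad site is within time $d/n$ of a member, or shares a packet with two members. In the second case its value is included in $\mathcal A_{k+1}(T',\beta)$ for one of $q^2$ functions $T'$. This proves \eqref{e:lines}.
\end{proof}

We use this lemma as follows. Suppose that $Y_b$ are $O(n)$ variables with $\|Y_b\|_1\lessapprox\Lambda$, and that outside a negligible event only $O(1)$ of the $|Y_b|$ exceed $Cn^C\Lambda$. Then
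\begin{equation}\label{e:overlap}
\Big\|P_{\ge4}\sum_bY_b\Big\|^2\le C\sum_b\|P_{\ge4}Y_b\|^2+Cn^C\Lambda\sum_b\|Y_b\|_1 .
\end{equation}
Without the projections this follows from a pointwise application of Cauchy--Schwarz. To insert them, note that hypercontractivity gives $\|(1-P_{\ge4})Y\|\le C_p\|Y\|_p$ for $p>1$. For $p$ close to one this is $\lessapprox\|Y\|_1$, up to a negligible error.

\subsection{Proof of Proposition~\ref{p:rec}}
Take a system of resolution $a=n^3/\sqrt d$ with $\sum\chi_s^2=1$ on $[-L/d,L/d]$. Let $G=d^{-1}\int F_t\,\eta(t/d)\,dt$, where $\eta\ge0$ is a fixed smooth bump on $[0,1]$. Then $u(d)\le C\|P_{\ge4}G\|^2$. Write $G=\sum_bG_b$ using a smooth partition of unity adapted to the blocks. By (W1) only packets $(s,y)$ with $|y|\le10L$ matter.

Place the packet $(s,y)$ at the point $(d\sin\theta_s,y)$. Put $w_*=n^6\sqrt d$. For dyadic multiples $w\le100L$ of $w_*$, consider the squares of side $w$ with corners in $(w/2)\mathbb Z^2$. A column of such squares lies in a band of width $\alpha=O(w/d)$.

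Divide each square into cells of side $w/n^2$, and order the cells lexicographically in each of the two possible ways. A \emph{class} consists of the tuples of packets that lie in a given square and have given first and last cells for one of the orders, where these two cells must be at least $w/5$ apart. Restriction to a class is a mixed projection whose four sets are simple. Every tuple belongs to $O(1)$ classes, and to at least one unless it lies in a square of side $w_*$. Hence
\begin{equation}\label{e:split}
\|P_{\ge4}G\|^2\le\sum_{\text{classes}}\|P_{\ge4}\Pi G\|^2+\sum_{\mathcal R\text{ of side }w_*}\|P_{\ge4}\Gamma_{\mathcal R}G\|^2 .
\end{equation}

\emph{Step 1: the classes.} The difference between the heights of the two extreme cells of a class is an affine function of $t$, up to $O(w/n^2)$. It exceeds $w/n$ in absolute value outside $O(1)$ blocks, and we set aside the terms $G_b$ that meet those blocks.

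At the remaining times let $y_0(t)$ be midway between the two cells. Then $\Pi F_t=\Pi\Gamma(\rho\tilde\chi)v_t$, with $v_t$ as in Lemma~\ref{l:blocks}(2). Indeed, by (W1), each of the three terms by which $v_t$ differs from $\Gamma_EF_t$ ignores one of the two cells after $\Gamma(\rho\tilde\chi)$ is applied, and so is annihilated by $\Pi$. Thus $|\Pi F_t|$ is bounded by four terms of the form $\sT_E|v_t|$. Lemma~\ref{l:blocks}(2) and \eqref{e:overlap} give
\[
\|P_{\ge4}\Pi G\|^2\le C\sum_b\|P_{\ge4}\Pi G_b\|^2+Cn^C\Lambda{\sum_b}'\|\Pi G_b\|_1,
\]
where the prime omits the terms set aside.

Summed over all classes, the first terms give at most $C\sum_b\|P_{\ge4}G_b\|^2$. For the second terms, the classes in one column split into $n^C$ families to which Lemma~\ref{l:L1} applies with $m=w/n^2$. There are $O(L/w)$ columns, so the total is
\begin{equation}\label{e:new}
\lessapprox\sum_w\frac Lw\Big(\frac wd\Big)^2L^2d^{-5/8}\,L^{19/8}w^{-13/8}\lessapprox L^{43/8}d^{-47/16}.
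\end{equation}

\emph{Step 2: the smallest squares.} For each column of squares of side $w_*$ we pass to a new system. It has a single row and resolution $a=Cw_*/d$, and its cutoff equals one on the directions of that column. We keep the notation $G,G_b,m$ for the new system. By (W1), the term of a square $\mathcal R$ in \eqref{e:split} is at most $\|P_{\ge4}\Gamma_EG\|^2$, where $E$ is the range of $y$ in $\mathcal R$ enlarged threefold.

Split each $G_b$ smoothly into pieces $G_i$ of duration $a^{-2}$, centred at times $t_i$. By (W1), $\Gamma_EG_i=\sT_E\Gamma_{E_i}G_i$ for an interval $E_i$ of frame $t_i$ with length $\lambda^2w_*$. Divide $E_i$ into windows of length $10m$. Sorting tuples by their first and last windows gives
\[
\Gamma_{E_i}G_i-\E G_i=\sum_jU_{ij}+V_i .
\]
Here $U_{ij}$ collects the tuples that start in window $j$ and end in window $j$ or $j+1$, and $V_i$ is a sum of $n^C$ mixed projections of $G_i$.

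Suppose that $|t_i-t_{i'}|\approx ka^{-2}$ with $k\ge1$. By (W2), the covariance of $P_{\ge4}\sT_EU_{ij}$ and $P_{\ge4}\sT_EU_{i'j'}$ is at most $C\lambda^Ck^{-2}\|P_{\ge4}U_{ij}\|\|P_{\ge4}U_{i'j'}\|$. By (W1) it is negligible for all but $Ck$ values of $j'$. Schur's test gives, for any set of indices $i$,
\begin{equation}\label{e:schur}
\Big\|P_{\ge4}\sT_E\sum_{i,j}U_{ij}\Big\|^2\le C\lambda^C\sum_i\|P_{\ge4}\Gamma_{E_i}G_i\|^2 .
\end{equation}

Each mixed projection in $V_i$ satisfies $\Pi F_t=\Pi v_t$, where $v_t$ is defined in frame $t_i$ with $r=2|E_i|\lessapprox m$. Conditional expectations in this frame preserve thinness. So $|\Pi F_t|$ is bounded by a function as in Lemma~\ref{l:blocks}(1), and \eqref{e:overlap} applies to
\[
Y_b=\sT_E\sum_{i\in b}V_i=\Gamma_EG_b-\E G_b-\sT_E\sum_{i\in b}\sum_jU_{ij}.
\]
Together with \eqref{e:schur} this gives
\[
\|P_{\ge4}\Gamma_EG\|^2\le C\sum_b\|P_{\ge4}\Gamma_EG_b\|^2+C\lambda^C\sum_i\|P_{\ge4}\Gamma_{E_i}G_i\|^2+Cn^C\Lambda\sum_i\|V_i\|_1 .
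\]
Now sum over the squares. By Lemma~\ref{l:L1} the last terms again obey \eqref{e:new}. In the other terms, the intervals belonging to one column overlap $O(\lambda^2)$ times, and the cutoffs of different columns overlap $O(1)$ times.

\emph{Step 3: conclusion.} We are left with sums of squared norms of smooth pieces of duration $d'\in\{d/n,a^{-2}\}$, with all directions in $S_{CL/d}$. There are $O(d/d')$ pieces, and each contributes at most $C(d'/d)^2u(CL/d,d'/\lambda)$. By \eqref{e:rot} their sum is at most $C(d'/d)^2u(d'/2\lambda)$. Together with \eqref{e:new}, this proves the proposition. \qed

\section{Information arguments}\label{s:info}

\subsection{Two inequalities}
We write $\Ent$ for Shannon entropy. Recall that the mutual informations between a variable $\tau$ and independent variables sum to at most $\Ent(\tau)$. A discrete function $\tau$ of independent variables $Z_1,Z_2,\dots$ is a \emph{transcript} if each of its level sets is a product set.

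\begin{lemma}\label{l:info}
\leavevmode
\begin{itemize}
\item[(a)] Let $\tau$ be a transcript, and suppose that each $Z_i$ has independent coordinates $Z_i^1,\dots,Z_i^K$. Let $\Psi=\sum_{j,g}\psi_{jg}(Z_{2j-1}^g,Z_{2j}^g)$, where $|\psi_{jg}|\le4$ and $\psi_{jg}$ has mean zero in each argument separately. Then $\|\E[\Psi\mid\tau]\|^2\le C\Ent(\tau)$.
\item[(b)] Let $p_i\ge0$ be finitely many variables with $\E\prod_{i\in J}p_i=1$ for every set $J$, and put $\epsilon_i=\E(\sqrt{p_i}-1)^2$. Then
\[
\E|(p_1-1)(p_2-1)|\le C(\epsilon_1+\epsilon_2),\qquad\E\Big(\prod_i\sqrt{p_i}-1\Big)^2\le C\sum_i\epsilon_i .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $Z_i$ remain independent given $\tau$, so the contributions of different $j$ to $\E[\Psi\mid\tau]$ are orthogonal. It therefore suffices to treat $\Psi=\sum_g\psi_g(X^g,Y^g)$, and to bound $\|\E[\Psi\mid\tau]\|^2$ by the sum of the informations in $\tau$ about $X$ and about $Y$.

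Let $\mathsf A_g$ be conditional expectation given $(\tau,X^{\le g},Y)$, and $\mathsf B_g$ given $(\tau,X,Y^{\ge g})$. These operators commute. The projections $\Delta_g=(\mathsf A_g-\mathsf A_{g-1})(\mathsf B_g-\mathsf B_{g+1})$ are orthogonal to each other and to functions of $\tau$. Also $\Delta_g\Psi=(1-\mathsf A_{g-1})(1-\mathsf B_{g+1})\psi_g$. Bessel's inequality gives
\[
\|\E[\Psi\mid\tau]\|^2\le\sum_g\big(\|\psi_g\|^2-\|\Delta_g\Psi\|^2\big)\le\sum_g\big(\|\mathsf A_{g-1}\psi_g\|^2+\|\mathsf B_{g+1}\psi_g\|^2\big).
\]
By Pinsker's inequality, $\|\mathsf A_{g-1}\psi_g\|^2$ is at most a constant times the information between $\tau$ and $X^g$ given $X^{<g}$. The terms with $\mathsf B$ are similar, and the chain rule completes the proof.

(b) The product $(p_1-1)(p_2-1)$ has mean zero. When it is negative, one factor lies in $[-1,0]$, so its size is at most $C\sum_{i=1,2}(\sqrt{p_i}-1)^2$. This gives the first bound.

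For the second, put $V=\sum(\sqrt{p_i}-1)^2$ and $S=\sum\log\frac{1+p_i}2$. We have $\E e^S=1$ and $\frac{p-1}2-\log\frac{1+p}2\le C(\sqrt p-1)^2$. Hence $\E(e^S-1-S)=-\E S\le C\,\E V$. Pointwise,
\[
1-\prod\sqrt{p_i}\le-S+CV+2(e^S-1-S).
\]
For $V\le1/4$ this holds because $\sum\log\sqrt{p_i}=S+O(V)$. For $V>1/4$ it holds because the left side is at most one. Now take expectations, and note that $\E(\prod\sqrt{p_i}-1)^2=2\E(1-\prod\sqrt{p_i})$.
\end{proof}

\subsection{Following a nodal line}
We now build the transcripts used for both Lemma~\ref{l:L1} and Lemma~\ref{l:tree}, with $m$ as in the lemma in question. Move $te_0$ to the origin. Let $x$ denote the variables of the band, and let $f^{\rm band}$ be the field they produce.

\emph{Many copies of the band.} Put $K=\lfloor cm/(\alpha L)\rfloor$, which is large because $d\ge L^{1.48}$. For $1\le g\le K$ let $f^g$ be independent copies of $f^{\rm band}$, rotated through the angles $Cg\alpha$. Their spectra are disjoint, so we can realise the RPW as $\sum_gf^g$ plus an independent remainder. Since $F$ is rotation invariant, its conditional expectation given the variables of one copy is the same function for every $g$, namely $\E[F_t\mid x]$. We may therefore identify $x$ with the variables of copy $g_0$, where $g_0$ is uniform and independent of everything else.

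For small $c$ these rotations move points of $B(3L)$ by at most $m/10$. By (W1) we may cut off the kernels smoothly so that, in every copy, a variable of height $y$ has no effect at vertical distance greater than $2m$ from $y$. By the proof of Lemma~\ref{l:stab}, this moves the nodal set by a negligible isotopy outside a negligible event. That event can be ignored, because the counts used below are bounded by numbers of zeros on segments, whose moments are bounded by powers of $L$ \cite[Chapter 3]{AW}.

\emph{Cuts and links.} Let $\cC$ be a set of heights, called \emph{cuts}, that are at least $10m$ apart. The \emph{strip} of a cut $y$ is the part of $B(3L)$ within vertical distance $m$ of $y$. Its \emph{gap} is $[y-3m,y+3m]$. Let $\sG(\cC)$ be the union of the gaps, and call the components of its complement \emph{slabs}.

The \emph{shared} variables are $g_0$, the remainder field, the angle $\omega$ in \eqref{e:F} (regarded as random), the ranks defined below, and the variables of all copies with heights in $\sG(\cC)$. The other variables form independent vectors $Z_i$, one for each slab, with one coordinate for each copy.

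A \emph{link} is a nodal arc in a strip that joins its two sides. The links are determined by the shared variables, and we number those of each strip from left to right. By Proposition~\ref{p:cross}, outside a negligible event each strip has at most $\lambda Lm^{-1/4}$ links.

\emph{Transcripts.} Fix a set $\cC_0$ of \emph{primary} cuts. Give their links independent uniform ranks. From each primary link $e$, follow the nodal line with $\{f>0\}$ on the left. Stop when it returns to $e$, traverses a primary link of lower rank, or leaves $B(3L)$. Here $e$ runs over $\lambda Lm^{-1/4}$ labels for each primary cut, and the path is empty if the label is unused. Each loop that contains a primary link is completed from exactly one $e$.

Let $\cC$ be a set of cuts, each of which is primary or at least $10m$ from $\cC_0$. Let $\tau_e^\cC$ record
\begin{itemize}
\item the links of $\cC$ that the path traverses, in order, and how the path ends;
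\item the bounding rectangles, in orientation $\omega$, of the pieces between these links, rounded to $\lceil\log^2L\rceil$ binary places.
\end{itemize}
Each piece is determined by its starting link, the shared variables and a single $Z_i$. So, given the shared variables, $\tau_e^\cC$ is a transcript. Adding cuts refines it.

A path that starts $j$ primary links before a given link reaches it with probability at most $1/j$. So each link is recorded $O(\log L)$ times on average, and
\begin{equation}\label{e:ent}
\sum_e\Ent(\tau_e^\cC\mid\text{shared})\lessapprox(|\cC|+|\cC_0|)\,Lm^{-1/4}.
\end{equation}

Suppose that $\cC\supset\cC_0$. Up to a negligible error, the sum over loops in \eqref{e:F} equals
\begin{equation}\label{e:loops}
\sum_e\phi_e+\sum_i\Phi_i .
\end{equation}
Here $\Phi_i$ counts loops without primary links, and depends only on the shared variables and one slab of $\cC_0$. The term $\phi_e\in[0,1]$ is the weight of the loop completed from $e$, if there is one. It is a function of $\tau_e^\cC$ and the shared variables. This remains true for $\star=\ES$: the exterior of a loop lies to the left of its leftmost link in a strip, and the sign of $f$ there is known from the shared variables.

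\begin{proof}[Proof of Lemma~\ref{l:L1}]
Place cuts between $E_j^+$ and $E_j^-$, and between consecutive $E_j$, and let all of them be primary. Put $\psi_j=\Pi_j\operatorname{sign}(\Pi_jF_t)$. Let $\Psi$ be the sum over $j$ and $g$ of $\psi_j$ evaluated on copy $g$. Given the shared variables, $\Psi$ is as in Lemma~\ref{l:info}(a), and it is orthogonal to each $\Phi_i$. Therefore
\[
K\sum_j\|\Pi_jF_t\|_1=\E[F\Psi]=\sum_e\E\big[\phi_e\,\E[\Psi\mid\tau_e,\text{shared}]\big].
\]
We have $\sum_e\E\phi_e^2\le\E F\lessapprox L^{3/4}$. By Cauchy--Schwarz, Lemma~\ref{l:info}(a) and \eqref{e:ent}, the right side is $\lessapprox L^{3/8}(L^2m^{-5/4})^{1/2}$. Divide by $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:tree}]
Take $\cC_0=\{y_0\}$. For a set $U$ of heights, let $x_U$ be the variables of copy $g_0$ at those heights. Suppose that $U\subset U'$ and that $U'\setminus U$ avoids $\sG(\cC)$. Consider the two laws of $(\text{shared variables},\tau_e^\cC)$ given $x_{U'}$ and given $x_U$. Let $H_\cC(U'|U)$ be the sum over $e$ of their squared Hellinger distances $\int(\sqrt{dP}-\sqrt{dP'})^2$. This is a function of $x_{U'}$, with the following properties.
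\begin{itemize}
\item[(H1)] It increases when cuts are added to $\cC$.
\item[(H2)] If $U\subset\sG(\cC)$ and $|\cC|=O(n)$, its mean is $\lessapprox\Lambda$. Indeed, squared Hellinger distance is at most relative entropy, so each term has mean at most the conditional information in $\tau_e^\cC$ about copy $g_0$. Averaging over $g_0$ and using \eqref{e:ent} gives $\lessapprox Lm^{-1/4}/K\lessapprox\Lambda$.
\item[(H3)] The likelihood ratio of the two laws is a product of factors, one for each slab that meets $U'\setminus U$, and these satisfy the hypothesis of Lemma~\ref{l:info}(b). The factor of a slab is determined by the shared variables and the transcript belonging to its two bounding cuts. So if $U'\setminus U$ is a single slab, then $H_\cC(U'|U)$ is the same for all $\cC$ having this slab.
\end{itemize}
For an interval $I$ of the tree, let $\partial I$ be its two endpoints and define
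\[
\pi_I=H_{\partial I}\big(I\cup\sG(\partial I)\,\big|\,\sG(\partial I)\big).
\]
If $I$ has no children then $\pi_I$ is thin, and we take $\vartheta_I=\pi_I$.

Otherwise let $\cC'$ consist of the endpoints of the children, and put $\sG'=\sG(\cC')$. The triangle inequality, (H1), (H3) and Lemma~\ref{l:info}(b) give
\begin{align*}
\pi_I&\le2H_{\partial I}(\sG'|\sG(\partial I))+2H_{\cC'}(I\cup\sG'|\sG')\\
&\le2H_{\partial I}(\sG'|\sG(\partial I))+C\sum_{I'}H_{\cC'}(I'\cup\sG'|\sG').
\end{align*}
The term of a child $I'$ still depends on gaps far from $I'$. To remove them, let $\cC''$ consist of $\partial I'$ and the heights $y\pm10m$ for $y\in\cC'\setminus\partial I'$. By (H3) we may replace $\cC'$ by $\cC''$ in this term. Work under the law given $x_{\sG(\partial I')}$. Let $p$ be the likelihood ratio for conditioning on $x_{I'}$, and $p'$ the ratio for conditioning on the rest of $x_{\sG'}$. The term is the sum over $e$ of
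\begin{align*}
\E\,p'(\sqrt p-1)^2&\le2\E(\sqrt{pp'}-1)^2+2\E(\sqrt{p'}-1)^2\\
&\le C\,\E(\sqrt p-1)^2+C\,\E(\sqrt{p'}-1)^2,
\end{align*}
where we used Lemma~\ref{l:info}(b) again. So it is at most $C\pi_{I'}+CH_{\cC''}(\sG'|\sG(\partial I'))$. We may therefore take
\[
\vartheta_I=2H_{\partial I}(\sG'|\sG(\partial I))+C\sum_{I'}H_{\cC''}(\sG'|\sG(\partial I')).
\]
This depends only on $x_{\sG'}$, so it is thin. The means of $\pi_I$ and $\vartheta_I$ are bounded by (H2).

Finally take $\cC=\{y_0,y_0\pm r\}$, and work under the law given $x_{\sG(\{y_0\})}$. Let $p_\pm$ be the likelihood ratios for conditioning on $E^\pm$. The mixed projection annihilates the terms $\Phi_i$ in \eqref{e:loops}, so
\[
v_t=\sum_e\E\big[\phi_e(p_+-1)(p_--1)\big].
\]
The first bound in Lemma~\ref{l:info}(b) gives $|v_t|\le C\,\Gamma_E(\pi_{I^+}+\pi_{I^-})$. Replacing every $\pi_I$ and $\vartheta_I$ by its image under $\Gamma_E$ preserves the other properties and completes the proof.
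\end{proof}

\appendix
\section{Crossing arguments}\label{a:cross}

In this appendix we prove Proposition~\ref{p:cross}. Turning $k$ horizontal crossings into $k$ vertical ones takes about $k^2$ local changes of topology, while two events that are not too unlikely can be coupled using about $r^{3/2}$ such changes. These changes occur at the quasi-critical points of \cite{BMM22}.

Fix a small $\epsilon>0$, and put $\Delta=r^{1-\epsilon}$. Let $\Omega$ be the event that, in $B(100r)$, every edge of the grid $\mathbb Z^2$ carries at most $r^\epsilon$ zeros and $|f|+|\nabla f|\ge r^{-A'}$. The number of zeros on an edge has all moments \cite[Chapter 3]{AW}. Together with the proof of Lemma~\ref{l:stab}, this gives $\PP(\Omega^c)=O(r^{-A})$ if $A'$ is large.

\begin{lemma}\label{l:rect}
Let $0<b\le a-\Delta$ and $a\le20r$. Let $\mathcal E$ be the event that $\Omega$ holds and that $k$ disjoint nodal arcs in $[-a,a]\times[-b,b]$ join its left and right sides. If $\PP(\mathcal E)\ge r^{-A}$, then $k\le Cr^{3/4+2\epsilon}$.
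\end{lemma}

\begin{proof}
\emph{Coupling.} Write the RPW as $\sum_{j\le J}s_jg_j$, where the $g_j$ are independent RPWs, $s_j^2=2^{-j}$ for $j<J$, $s_J=s_{J-1}$, and $J$ is a large multiple of $\log r$. Let $(g_j')$ have the law of $(g_j)$ conditioned on $\mathcal E$. Its relative entropy is at most $A\log r$.

Talagrand's inequality \cite{Tal} states that a law with relative entropy $H$ with respect to a Gaussian measure can be coupled to it with mean squared Cameron--Martin distance at most $2H$. Apply it successively to the conditional law of each $g_j'$ given the earlier ones. We obtain a coupling in which $g_j$ is independent of $(g_i,g_i')_{i<j}$, and
\[
\sum_j\E\|g_j'-g_j\|_{\rm CM}^2\le2A\log r .
\]
Put $f_j=\sum_{i\le j}s_ig_i'+\sum_{i>j}s_ig_i$ and $p_j=f_j-f_{j-1}$. Then $f_0$ is an RPW, $f_J\in\mathcal E$, and the law of each $f_j$ has density at most $r^A$ with respect to that of $f$.

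\emph{Bad squares.} For a unit square $Q\subset B(100r)$ let $\eta_Q=\sup_Q(|p_j|+|\nabla p_j|)$. Plancherel's theorem in the transverse variable, applied to four arcs of the circle, gives $\int_{B(r)}p^2\le Cr\|p\|_{\rm CM}^2$. The same holds for derivatives. So by the Sobolev inequality
\begin{equation}\label{e:trace}
\E\sum_Q\eta_Q^2\le Cs_j^2\,r\log r .
\end{equation}
Call $Q$ bad at step $j$ if it contains a point where $|f_j|\le\eta_Q$ and $|\nabla f_j|\le2\eta_Q$. With probability close to one no square is bad at step $J$, because $f_J\in\Omega$ and $s_J$ is a large negative power of $r$.

Let $j<J$. The function $J_Q=J_0(|\cdot-x_Q|)$, with $x_Q$ the centre of $Q$, is at least $1/2$ on $Q$. Splitting off the value at $x_Q$ of $\sum_{i>j}s_ig_i$, we can write $f_j=J_Q\,(u+s_jZ)$, where $Z$ is a standard Gaussian independent of $(u,p_j)$.

Yomdin's quantitative Sard theorem \cite{Yom} implies that $\{u(x):x\in Q,\ |\nabla u(x)|\le\eta\}$ is covered by $C_l(1+\|u\|_{C^l}/\eta)^{2/(l-1)}$ intervals of length $\eta$. Apply it with $\eta=C(\eta_Q+s_j/r)$ and $l$ large. This gives
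\[
\PP(Q\text{ is bad}\mid u,p_j)\le Cr^\epsilon\,(\eta_Q/s_j+1/r)\,(1+\|u\|_{C^l}).
\]
The density bound gives $\E\|u\|_{C^l}^2\le C\log r$. By \eqref{e:trace} and Cauchy--Schwarz, the expected number of bad squares over all steps is at most $Cr^{3/2+\epsilon}\log^2r$.

\emph{Intersections.} Outside the bad squares, the zeros of $f^s=f_j-sp_j$, $0\le s\le1$, move with velocity $p_j\nabla f^s/|\nabla f^s|^2$, which has length at most one. Cut this vector field off smoothly and take its flow. This is a homeomorphism that moves points by at most one, and carries the sign of $f_j$ to that of $f_{j-1}$ except near bad squares.

Make the same construction for the event $\mathcal E$ rotated by a right angle, with the same $f_0$. Fix an outcome for which both chains together have at most $Cr^{3/2+\epsilon}\log^2r$ bad squares, and compose all the homeomorphisms. The composition moves points by $O(\log r)$. It carries the sign of a function in $\mathcal E$ to that of a function in the rotated event, except within $O(\log r)$ of bad squares.

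The first function is positive on $k$ paths running beside its horizontal crossings. The second is negative on $k$ paths running beside its vertical crossings. Since $a-b\gg\log r$, the image of each positive path meets each negative path, and it can do so only within $O(\log r)$ of a bad square. By the definition of $\Omega$, each such neighbourhood meets at most $Cr^\epsilon\log^2r$ paths of either family. Hence $k^2\le Cr^{3/2+3\epsilon}\log^6r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cross}]
Call an arc \emph{elongated} if it lies in a rectangle whose length exceeds its width by at least $1000\Delta$, and joins the two short sides. We claim that, on $\Omega$, every nodal arc in $B(10r)$ of diameter at least $r$ has an elongated sub-arc.

Suppose that an arc of diameter $\varrho\ge cr$ has none. Consider the sub-arc between two points $z,z'$ at distance $\varrho$. It stays within $\sqrt3\varrho/2$ of the line through $z$ and $z'$, and its width across this line exceeds $\varrho-1000\Delta$. So its two extreme points in the transverse direction are both at least $\varrho/10$ from the line. The part from $z$ to the first of these points has diameter at least $\varrho/10$. The part between them has diameter at least $\varrho-1000\Delta$.

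Repeating this within the latter part, we find $cr^\epsilon$ disjoint sub-arcs of diameter at least $\varrho/20$. After $\lceil3/\epsilon\rceil$ generations we have $cr^3$ disjoint nodal arcs of diameter at least $cr$. Each meets the grid, which contradicts the definition of $\Omega$. This proves the claim.

Every elongated arc in $B(10r)$ crosses lengthwise one of $O(r^{5\epsilon})$ fixed rectangles congruent to those of Lemma~\ref{l:rect}. By that lemma and the invariance of $f$ under rigid motions, the number of disjoint arcs is $O(r^{3/4+7\epsilon})$ outside an event of probability $O(r^{5\epsilon-A})$. Since $\epsilon$ and $A$ are arbitrary, the first assertion follows. The bound on $\|F_L\|$ follows because $F_L\le CL^2$.
\end{proof}

\end{document}
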